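\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bk}{\mathbb K}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{The gauge action and the regular indices of a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every prime $p$ and every even $N$, at least $\frac14N^{3/4}$ of the numbers $B_2/2,B_4/4,\dots,B_N/N$ have numerator prime to $p$. For $N\le p/2$ the class number bound gives no information, and the classical algebraic argument stops at order $\sqrt N$. The theorem follows from a result of Goldbach type: every even $n$ with $4\le n\le p-3$ is a sum of two even indices whose Bernoulli numbers are prime to $p$ in more than $\sqrt n/3$ ways. The proof reduces modulo $p$ the Bernoulli identities that encode the gauge action of a differential graded Lie algebra. It also applies to critical values of cusp forms.
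\end{abstract}

\section*{Introduction}

We call an even integer $k\ge2$ a {\em regular index} of the prime $p$ if $p$ does not divide the numerator of $B_k/k$, where $B_k$ is the $k$th Bernoulli number. Write $r_p(N)$ for the number of regular indices $k\le N$. When $k\le p-3$, the Herbrand--Ribet theorem says that $k$ is regular exactly when the $\omega^{1-k}$-component of the $p$-class group of $\bq(\mu_p)$ vanishes. Here $\omega$ is the Teichm\"uller character, and \cite{wash} is our reference for cyclotomic fields.

Nearly all indices of a large prime are expected to be regular, but little has been proved for an arbitrary prime. The number $i(p)$ of irregular indices below $p$ satisfies $p^{i(p)}\mid h^-(\bq(\mu_p))$. Carlitz's estimate of this class number \cite{carlitz} therefore gives $i(p)<p/4$, and so
\begin{equation}\label{carlitz}
r_p(N)>\frac N2-\frac p4,\qquad N\le p-3\ \text{even}.
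\end{equation}
This is empty for $N\le p/2$. In that range one can imitate Eichler's argument \cite{eichler}: the series $\coth(ax/2)$, $1\le a\le M$, stay linearly independent modulo $p$ after truncation in degree about $M^2$. The outcome is
\begin{equation}\label{eichler}
r_p(N)\gg\sqrt N.
\end{equation}

More is known if exceptional primes are allowed. For a set of primes of density one, all even indices up to $\sqrt p/(\log p)^{\alpha}$, with $\alpha>1/2$, are regular \cite{chen}. However, we know of no published bound that improves the order of magnitude in (\ref{eichler}) for all $p$ and $N$. Our main result does so.

\begin{theorem}\label{main}
For every prime $p$ and every even integer $N\ge2$,
$$
r_p(N)\ge\frac14\,N^{3/4}.
$$
\end{theorem}

We deduce it from the following statement about a single weight.

\begin{theorem}\label{goldbach}
Let $p$ be a prime and $n$ an even integer with $4\le n\le p-3$. Then there are more than $\sqrt n/3$ even integers $k$, $0\le k\le n$, such that
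$$
B_kB_{n-k}\not\equiv0\pmod p.
$$
\end{theorem}

Let us explain where these bounds come from. The gauge action on Maurer--Cartan elements is represented by the Lawrence--Sullivan Lie algebra \cite{lasu}, whose differential involves the Bernoulli numbers. Buijs, Carrasquel-Vera and Murillo \cite{bcm} translated the equation $\partial^2=0$ into a system of linear relations among the products $B_kB_{n-k}$, and recovered from it the identities of Euler and Miki. We regard this system as the set of equations of a linear code over $\mathbb F_p$, and show that each non-zero codeword has more than $\sqrt n/3$ non-zero entries. This is again a square root bound. But it counts {\em pairs} of regular indices with a prescribed sum, and adding it over all sums produces the exponent $3/4$.

The tools are known ones. The relations of \cite{bcm} are the homogeneous components of the addition formula for the cotangent, which also gives the three-term relation for the periods of Eisenstein series \cite{zagier}. The bound for codewords rests on the Wronskian inequality of Voloch \cite{voloch} and Brownawell--Masser \cite{bm}. An inequality of this kind was applied to lacunary polynomials, including in large characteristic, in \cite{cgkps}. Finally, we need the codeword $(B_kB_{n-k})_k$ to be non-zero even when $p$ divides $B_n$. We obtain this from Apostol's reciprocity law \cite{apostol} and Washington's theorem on class numbers \cite{wash78}, in the spirit of Stevens's treatment of Eisenstein cocycles of weight two \cite{stevens}. This step is closely related to Harder's theorem on denominators of Eisenstein classes, for which see \cite{bs}.

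Theorem \ref{main} falls short of a positive proportion of regular indices, and it does not improve the bound $i(p)<p/4$. Remark \ref{limit} explains what stands in the way.

Section 1 studies the gauge identities over a field of characteristic zero or of large characteristic. In Section 2 we prove the two theorems above and, in Theorem \ref{cusp}, an analogue for cusp forms.

\section{The gauge identities and their sparse solutions}

We first put the identities of \cite{bcm} in a form suited to reduction modulo $p$. Set
$$
\varphi(s)=\frac{s}{e^s-1}=\sum_{k\ge0}\frac{B_k}{k!}s^k,\qquad
F(s)=\frac{\varphi(s)}s+\frac12=\frac12\coth\frac s2=\sum_{k\ \text{even}}\frac{B_k}{k!}s^{k-1}.
$$
The Lawrence--Sullivan Lie algebra is the complete free Lie algebra on two Maurer--Cartan elements $\alpha,\beta$ and an element $\xi$ of degree zero, with
$$
\partial\xi=[\xi,\beta]+\varphi(\ad_\xi)(\beta-\alpha).
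$$
Put $c_{(i,j)}=(-1)^jB_{i+j}/i!j!$. By \cite[\S1]{bcm}, the equation $\partial^2=0$ amounts to the vanishing of all the numbers
$$
\gamma_{(a,b,c)}=c_{(a,c)}\delta^0_b+\sum_{i=0}^a\sum_{j=0}^bc_{(i+j+1,c)}c_{(a-i,b-j)}-\sum_{i=0}^b\sum_{j=0}^cc_{(a,i+j+1)}c_{(b-i,c-j)}.
$$
Take variables $u,v,w$ and write $x=u-v$, $y=v-w$, $z=w-u$, so that
$$
x+y+z=0.
$$
Since $\sum c_{(i,j)}u^iv^j=\varphi(u-v)$ and $F$ is odd, we find
\begin{align*}
\sum\gamma_{(a,b,c)}u^av^bw^c
&=\varphi(x+y)+\varphi(x)\frac{\varphi(x+y)-\varphi(y)}x-\varphi(y)\frac{\varphi(x)-\varphi(x+y)}y\\
&=z\Bigl(F(x)F(y)+F(y)F(z)+F(z)F(x)+\frac14\Bigr).
\end{align*}
The vanishing of the last factor is the addition formula for $\coth$.

Fix an even integer $n\ge4$. Taking the component of degree $n-2$ of that factor and multiplying it by $xyz$, we obtain
\begin{equation}\label{gauge}
\sum_{\substack{k=0\\ k\ \text{even}}}^n g_k\bigl(x^ky^{n-k}z+y^kz^{n-k}x+z^kx^{n-k}y\bigr)=0,
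\end{equation}
where
\begin{equation}\label{bern}
g_k=\frac{B_kB_{n-k}}{k!\,(n-k)!}.
\end{equation}

\begin{definition}
A {\em gauge vector} of weight $n$ over a field $\bk$ is a vector $(g_0,g_2,\dots,g_n)$ with entries in $\bk$ such that $g_k=g_{n-k}$ and (\ref{gauge}) holds in $\bk[x,y]$, with $z=-x-y$.
\end{definition}

The aim of this section is the following bound.

\begin{theorem}\label{support}
Let $n\ge4$ be even, and let $\bk$ have characteristic zero or greater than $n+1$. Then every non-zero gauge vector of weight $n$ over $\bk$ has more than $\sqrt n/3$ non-zero entries.
\end{theorem}

A {\em circuit} is a linearly dependent finite family of vectors whose proper subfamilies are all independent. The next lemma is the three-point case of the inequality in \cite{voloch,bm}. We include its proof in order to keep track of the characteristic.

\begin{lemma}\label{wronskian}
Let $\bk$ have characteristic zero or greater than $d$. Suppose that the forms
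$$
f_i=x^{a_i}y^{b_i}z^{c_i}\in\bk[x,y],\qquad a_i+b_i+c_i=d,\qquad 1\le i\le m,
$$
form a circuit. Then
$$
d\le\min_ia_i+\min_ib_i+\min_ic_i+\binom{m-1}2.
$$
\end{lemma}

\begin{proof}
Setting $y=1$ does not change the linear relations among forms of degree $d$. The polynomial $f_i\in\bk[x]$ then has degree $d-b_i$, order $a_i$ at $0$, and order $c_i$ at $-1$.

Let $s=m-1$. Any $s$ of the $f_i$ are a basis of the same vector space. Hence their Wronskians are non-zero scalar multiples of a single polynomial $W$. To see that $W\ne0$, choose a basis of monic polynomials of degrees $d_1<\dots<d_s\le d$. In its Wronskian, the coefficient of $x^{\sum d_i-\binom s2}$ is $\prod_{i<j}(d_j-d_i)$, which is not zero in $\bk$.

Expanding the Wronskian that omits $f_j$ gives, for every $j$,
$$
\operatorname{ord}_0W\ge\sum_{i\ne j}a_i-\binom s2,\qquad
\operatorname{ord}_{-1}W\ge\sum_{i\ne j}c_i-\binom s2,
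$$
$$
\deg W\le sd-\sum_{i\ne j}b_i-\binom s2.
$$
In each inequality, choose $j$ so that the omitted exponent is the smallest one. Since $\operatorname{ord}_0W+\operatorname{ord}_{-1}W\le\deg W$ and $\sum_i(a_i+b_i+c_i)=md$, we get
$$
md-\min_ia_i-\min_ib_i-\min_ic_i\le sd+\binom s2,
$$
which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Suppose that a gauge vector has $t$ non-zero entries, with $0<t\le\sqrt n/3$. Then (\ref{gauge}) is a linear relation, with non-zero coefficients, among a set $M$ of $3t$ monomials in $x,y,z$ of degree $n+1$. They fall into the three families
$$
x^ky^{n-k}z,\qquad y^kz^{n-k}x,\qquad z^kx^{n-k}y,
$$
which are distinguished by the variable with odd exponent. Each family is linearly independent in $\bk[x,y]$.

Let $M_x$ be the set of monomials of $M$ in which $x$ has exponent at least $n/2+1$, and define $M_y$ and $M_z$ likewise. These three sets are disjoint, since the total degree is $n+1$.

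We claim that every circuit in $M$ is contained in one of them. The number $m$ of its elements satisfies $2\le m\le3t\le\sqrt n$, so that
$$
\binom{m-1}2=\frac{m^2-3m+2}2\le\frac n2-2.
$$
The circuit meets at least two of the families. By the cyclic symmetry of (\ref{gauge}), we may assume that it meets the first two. In the notation of Lemma \ref{wronskian} we then have $\min c_i\le1$ and $\min a_i\le1$. Therefore
$$
\min_ib_i\ge(n+1)-2-\Bigl(\frac n2-2\Bigr)=\frac n2+1,
$$
and the circuit lies in $M_y$. This proves the claim.

The space of linear relations among finitely many vectors is spanned by the relations supported on circuits. Thus (\ref{gauge}) is a sum of three relations, supported on $M_x$, $M_y$ and $M_z$ respectively. At least one of them is non-trivial and, by cyclic symmetry, so is the one supported on $M_y$. As $g_k=g_{n-k}$, it reads
$$
\sum_{\substack{0\le k<n/2\\ k\ \text{even}}}g_k\,y^{n-k}\bigl(x^kz+xz^k\bigr)=0.
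$$
For $y=1$ this is a non-trivial linear relation among the polynomials
$$
x(1+x)^k-(1+x)x^k,\qquad 0\le k<n/2,\quad k\ \text{even}.
$$
But the polynomial with index $k$ has degree $k$ and leading coefficient $k-1\ne0$. These polynomials are therefore independent, a contradiction.
\end{proof}

\section{Regular indices}

Fix a prime $p$ and an even integer $n$ with $4\le n\le p-3$. By the von Staudt--Clausen theorem, $B_0,\dots,B_n$ are $p$-integral, so (\ref{bern}) reduces to a gauge vector over $\mathbb F_p$. Before applying Theorem \ref{support} we must show that this reduction is not zero. We use three known results.

\medskip
\noindent{\em Reciprocity} \cite{apostol}. Let $m=n-1$, and let $\overline B_m$ be the function of period $1$ that agrees with the Bernoulli polynomial $B_m(X)$ on $[0,1)$. It is an odd function. For coprime integers $h$ and $c\ge1$, put
$$
s(h,c)=\sum_{a=1}^{c-1}\frac ac\,\overline B_m\Bigl(\frac{ah}c\Bigr).
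$$
If also $h\ge1$, then
\begin{equation}\label{apostol}
n\bigl(hc^ms(h,c)+ch^ms(c,h)\bigr)=mB_n+\sum_{\substack{k=0\\ k\ \text{even}}}^n\binom nkB_kB_{n-k}h^kc^{n-k}.
\end{equation}

\medskip
\noindent{\em Kummer congruences} \cite[Thm.~5.11, Cor.~5.13]{wash}. Fix an embedding $\overline\bq\subset\overline\bq_p$, and regard all Dirichlet characters as primitive. For $\chi$ of conductor $c$, write
$$
B_{j,\chi}=c^{j-1}\sum_{a=1}^c\chi(a)B_j(a/c).
$$
Let $\theta\ne1$ be an even character whose conductor is not divisible by $p^2$. Then the numbers
\begin{equation}\label{kummer}
\bigl(1-\theta\omega^{-j}(p)\,p^{j-1}\bigr)\frac{B_{j,\theta\omega^{-j}}}j,\qquad j\ge1,
\end{equation}
are $p$-integral and congruent to one another modulo $p$.

\medskip
\noindent{\em Washington's theorem} \cite{wash78}. If $\ell\ne p$ is a prime, the power of $p$ dividing the class number is bounded in the cyclotomic $\bz_\ell$-extension of an abelian number field. We use this for the tower $\bq(\mu_{2^ep})$, $e\ge2$.

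\begin{proposition}\label{nonzero}
There is an even $k$, $0\le k\le n$, with $B_kB_{n-k}\not\equiv0\pmod p$.
\end{proposition}

\begin{proof}
Assume the contrary. The case $k=0$ gives $p\mid B_n$, so the right hand side of (\ref{apostol}) is always divisible by $p$.

We first show, by induction on $c$, that
\begin{equation}\label{vanish}
s(h,c)\equiv0\pmod p\qquad\text{whenever } p\nmid c\ \text{and}\ (h,c)=1.
\end{equation}
This is clear for $c=1$, so let $c>1$. The sum $s(h,c)$ is odd in $h$ and depends only on $h$ modulo $c$. We may thus take $0<h<c$, and we may replace $h$ by $c-h$. Since $p\nmid c$, one of these two choices is prime to $p$, and we make that choice. Then $s(c,h)\equiv0$ by induction. As $nhc^m$ is prime to $p$, formula (\ref{apostol}) gives (\ref{vanish}).

Now let $c=2^e$ with $e\ge2$, and let $\chi$ be an odd character of conductor $c$. There is one for each such $e$. For every integer $a$,
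$$
\sum_{h\bmod c}\chi(h)\,\overline B_m\Bigl(\frac{ah}c\Bigr)=\overline\chi(a)\,c^{1-m}B_{m,\chi}.
$$
For odd $a$ this is a change of variable. For even $a$ both sides vanish, because $\chi(h+c/2)=-\chi(h)$ while $\overline B_m(ah/c)$ has period $c/2$ in $h$. Multiplying by $a/c$ and summing over $0<a<c$, we obtain
$$
\sum_{h\in(\bz/c)^\times}\chi(h)\,s(h,c)=c^{1-m}B_{1,\overline\chi}\,B_{m,\chi}.
$$
By (\ref{vanish}), the left hand side is divisible by $p$.

Next apply (\ref{kummer}) to $\theta=\chi\omega^m$, with $j=m$ and $j=1$. Since $2\le m-1<p-1$, the character $\chi\omega^{m-1}$ has conductor $2^ep$, and we get
$$
\frac{B_{m,\chi}}m\equiv B_{1,\chi\omega^{m-1}}\pmod p.
$$
As $B_{1,\overline\chi}$ is $p$-integral, it follows that, for every $e\ge2$,
\begin{equation}\label{product}
B_{1,\overline\chi}\,B_{1,\chi\omega^{m-1}}\equiv0\pmod p.
\end{equation}

We compare this with the class number formula \cite[Thm.~4.17]{wash},
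$$
h^-\bigl(\bq(\mu_{2^ep})\bigr)=Q\cdot2^ep\prod_{\psi}\Bigl(-\frac12B_{1,\psi}\Bigr),\qquad Q\in\{1,2\},
$$
in which $\psi$ runs over the odd characters of conductor dividing $2^ep$. The factors of conductor $p$ do not depend on $e$. All the other factors are $p$-integral. This is obvious when the conductor is a power of $2$, and otherwise it follows from (\ref{kummer}) with $\theta=\psi\omega$ and $j=1$.

The two characters in (\ref{product}) are odd, of conductors $2^e$ and $2^ep$. Hence, for $e\ge3$, the $p$-adic valuation of $h^-$ increases by at least $1$ in passing from $e-1$ to $e$. Since $h^-$ divides the class number, this contradicts Washington's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{goldbach}]
By Proposition \ref{nonzero}, the reduction of (\ref{bern}) is a non-zero gauge vector of weight $n$ over $\mathbb F_p$. Since $p>n+1$, Theorem \ref{support} applies to it.
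\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By von Staudt--Clausen, every even multiple of $p-1$ is a regular index. So $r_p(N)=N/2$ for $p=2,3$, and we may assume $p\ge5$. The indices $2$, $4$ and $6$ are regular for every prime, because
$$
\frac{B_2}2=\frac1{12},\qquad\frac{B_4}4=-\frac1{120},\qquad\frac{B_6}6=\frac1{252}.
$$
This settles the case $N\le6$, and shows that $r_p(N)\ge3$ for $N\ge6$.

Suppose that $6\le N\le p-3$. Let $S$ consist of $0$ and the regular indices up to $N$. Thus $S$ is the set of even $k$ with $0\le k\le N$ and $B_k\not\equiv0\pmod p$. For each even $n$ with $2\le n\le N$, more than $\sqrt n/3$ pairs in $S\times S$ have sum $n$. This is Theorem \ref{goldbach} if $n\ge4$, and is clear if $n=2$. Therefore
$$
\bigl(r_p(N)+1\bigr)^2\ge\frac13\sum_{j=1}^{N/2}\sqrt{2j}\ge\frac13\int_0^{N/2}\sqrt{2s}\,ds=\frac{N^{3/2}}9.
$$
Since $r_p(N)\ge3$, we conclude that
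$$
r_p(N)\ge\frac34\bigl(r_p(N)+1\bigr)\ge\frac14N^{3/4}.
$$
The bound then holds for $N=p-1$ as well, because $r_p(p-1)=r_p(p-3)+1$.

Finally, write an arbitrary even $N$ as $q(p-1)+N'$ with $0\le N'\le p-3$. By the classical Kummer congruences and the first sentence of this proof, the regularity of $k$ depends only on $k$ modulo $p-1$. Hence
$$
r_p(N)=q\,r_p(p-1)+r_p(N')\ge\frac14\Bigl(q(p-1)^{3/4}+(N')^{3/4}\Bigr)\ge\frac14N^{3/4},
$$
where the last step uses the subadditivity of $s\mapsto s^{3/4}$.
\end{proof}

The Bernoulli products are not the only gauge vectors. Let $f$ be a cuspidal Hecke eigenform of weight $n$ for $SL_2(\bz)$, and put $\Lambda(f,s)=(2\pi)^{-s}\Gamma(s)L(f,s)$. The values $\Lambda(f,k)$, for $k=2,4,\dots,n-2$, are not all zero, and by Manin's theorem \cite{manin} they are algebraic multiples of a single number. Given a prime $\mathfrak p$ of $\overline\bq$, we can therefore choose a period $\Omega$ such that the numbers $\Lambda(f,k)/\Omega$ are algebraic and $\mathfrak p$-integral, and at least one of them is a unit.

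\begin{theorem}\label{cusp}
If $\mathfrak p$ lies over a prime $p>n+1$, then more than $\sqrt n/3$ of the numbers $\Lambda(f,k)/\Omega$, $k=2,4,\dots,n-2$, are $\mathfrak p$-adic units.
\end{theorem}

\begin{proof}
Up to a constant, the odd period polynomial of $f$ is
$$
P(x,y)=\sum_{\substack{k=2\\ k\ \text{even}}}^{n-2}g_k\,x^{k-1}y^{n-k-1},\qquad
g_k=(-1)^{k/2}\binom{n-2}{k-1}\frac{\Lambda(f,k)}\Omega.
$$
It satisfies the Eichler--Shimura relations \cite{manin,zagier}
$$
P(x,y)+P(-y,x)=0,\qquad P(x,y)+P(x-y,x)+P(-y,x-y)=0.
$$
As $P$ is odd in each variable, the first relation says that $g_k=g_{n-k}$. The second, with $y$ replaced by $-y$, becomes
$$
P(x,y)+P(y,z)+P(z,x)=0.
$$
Multiplying by $xyz$ and setting $g_0=g_n=0$, we see that $(g_k)$ is a gauge vector. The binomial coefficients are prime to $p$, so its reduction modulo $\mathfrak p$ is not zero. Theorem \ref{support} gives the result.
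\end{proof}

\begin{remark}\label{limit}
The exponent $3/4$ is dictated by the term $\binom{m-1}2$ in Lemma \ref{wronskian}. If that term could be replaced by $O(m)$, the same proofs would give $r_p(N)\gg N$ for all $p$ and $N$. We have not been able to do this. The closely related question of a linear bound for the order of vanishing at $0$ of a sum of $m$ terms $cX^a(1+X)^b$ is raised in \cite{cgkps} and, as far as we know, is open even in characteristic zero.

On the other hand, no improvement of Theorem \ref{support} can show that almost all the entries of a gauge vector are non-zero. The left hand side of (\ref{gauge}) is a symmetric form of degree $n+1$ in $x,y,z$. It is therefore a polynomial in $xy+yz+zx$ and $xyz$, and lies in a space of dimension at most $(n+4)/6$. Counting unknowns, for all large $n$ there are non-zero gauge vectors in which at most $n/3+4$ of the $n/2+1$ entries are non-zero.
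\end{remark}

\end{document}
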